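\documentclass[12pt]{amsart}

\usepackage{amsthm, amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pos}{pos}
\newcommand{\id}{\mathrm{id}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}

\title[Growth in the $L^p$-metrics]{On the growth of area-preserving diffeomorphisms in the $L^p$-metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every nontrivial area-preserving diffeomorphism which is compactly supported in an open disc, or isotopic to the identity on a compact oriented surface of negative Euler characteristic, is undistorted in all $L^p$-metrics. The main step treats maps of positive topological entropy on an arbitrary compact oriented surface.
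\end{abstract}
\maketitle

\section{Introduction}
This article shows that, with few exceptions, the iterates of an area-preserving surface diffeomorphism move away from the identity at linear speed in the hydrodynamic metric. Let $S$ be a compact connected oriented Riemannian surface, possibly with boundary, whose area measure $\mu$ has mass one. Let $G$ be the group of time-one maps of smooth area-preserving isotopies $g_t$ with $g_0=\id$. If $u_t$ is the velocity field of the isotopy and $1\le p\le\infty$, one puts
\begin{equation*}
\|f\|_p=\inf_{g_1=f}\int_0^1\|u_t\|_{L^p(\mu)}\,dt,\qquad
\tau_p(f)=\lim_{n\to\infty}\frac{\|f^n\|_p}{n}.
\end{equation*}
For $p=2$ this is the distance whose geodesics are the motions of an ideal fluid, cf.~\cite{ak}. The map $f$ is {\em undistorted} if $\tau_p(f)>0$. The $L^p$-undistortion problem, as it is called in~\cite{br}, asks which maps have this property. Since $\tau_1\le\tau_p$, the strongest form of undistortion is the one for $p=1$.

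We prove in Theorem~\ref{t:main} that $\tau_1(f)>0$ for {\em every} $f\ne\id$ if $\chi(S)<0$. The same holds for all nontrivial Hamiltonian maps of the torus, and for all nontrivial maps of the disc or annulus which are the identity near the boundary. More generally, on the sphere, the disc and the annulus it holds for every map of infinite order with more than $\chi(S)$ interior periodic points. Rotations and translations show that some restriction is needed when $\chi(S)\ge0$. We do not decide which of the remaining maps are distorted, except that those of positive entropy are not.

Eliashberg and Ratiu~\cite{er} proved that the group of the disc has infinite diameter. Many undistorted elements were later found by averaging braid invariants over configurations of points, cf.~\cite{gl, bg, bs, bms}. Such a bound applies to a given $f$ only if the average is known to be nonzero, and homogeneous quasimorphisms vanish whenever $f$ is conjugate to its inverse. Brandenbursky~\cite{br} recently constructed invariants which detect some maps of the latter kind. Results for arbitrary maps were available for $p=\infty$ and for word metrics on finitely generated subgroups, by the work of Polterovich~\cite{pol} and of Franks and Handel~\cite{fh1}. These metrics control every single orbit, whereas for $p<\infty$ a set of small area can be moved almost for free.

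The main difficulty is the case of positive topological entropy. A horseshoe has area zero, and we know nothing about the orbits of typical points. We only use that $k$ random points are well spread over $S$ at any given iterate, up to a probability which is exponentially small in $k$. As long as they are, the horseshoe forces their braid through a sequence of bottlenecks. At the exceptional iterates we use more points, and an induction on $k$ shows that the resulting loss is polynomial in $k$. For maps of zero entropy we use the results of Le Calvez and Tal~\cite{lt} to find a nonzero asymptotic linking number. In both cases the braiding is estimated in the mean, using only the invariance of the measure and the integrability of a singular kernel. This method is used by Gambaudo and Lagrange~\cite{gl} for the disc and, together with the $L^1$ ergodic theorem, by Vogel~\cite{vog} for the asymptotic linking number of vector fields.

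We write $M$ for the closed surface obtained by attaching a disc, called a cap, to each boundary circle of $S$. Elements and isotopies of $G$ are extended to $M$ by coning. Replacing the metric while keeping $\mu$ changes $\|\cdot\|_1$ by a bounded factor, so we use a metric of constant curvature on $M$. The density of $\mu$ is bounded, hence
\begin{equation}\label{g:kernel}
\int_S\frac{d\mu(y)}{\dist(x,y)}\le C\qquad\text{for all }x\in M.
\end{equation}
The letter $C$ stands for constants which may depend on $S$ and $f$, but not on the number of iterates or of points. Logarithms have base $3$.

\section{Horseshoes and triangulations}

In this section and the next one, $f\in G$ has positive topological entropy. Our first goal is to assign to each ideal triangulation of a suitably punctured surface a position along the sequence of iterates.

\begin{defn}\label{d:stroke}
Let $Q$ be a topologically embedded square in the interior of $S$, with coordinates $(x,y)\in[-10,10]^2$.
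\begin{itemize}
\item[(i)] A {\em stroke} is a path in $[-9,9]^2$ such that the $x$-coordinates of its endpoints differ by at least $\frac12$.
\item[(ii)] A {\em bar} of height $h\in\{-5,0,5\}$ is a path in $[-7,7]\times(h-\frac12,h+\frac12)$ joining the lines $x=-7$ and $x=7$.
\item[(iii)] A {\em girdle} is a closed curve in $A=\{4\le\max(|x|,|y|)\le6\}$ which winds once around the origin.
\end{itemize}
\end{defn}

The following lemma is all that we need from the entropy hypothesis.

\begin{lem}\label{l:horse}
There are a square $Q$ and a power $F$ of $f$ with the following property. For each stroke $\sigma$ and each $h\in\{-5,0,5\}$, the path $F\circ\sigma$ has a subpath in $[-8,8]\times(h-\frac14,h+\frac14)$ joining $x=-8$ and $x=8$.
\end{lem}
\begin{proof}
An ergodic measure of positive entropy gives no mass to $\partial S$. By Katok's theorem~\cite{kat}, its support lies in the closure of the hyperbolic periodic points having a transverse homoclinic point. Let $o$ be such a point in the interior of $S$. Passing to a power, we assume that $o$ is fixed and has positive eigenvalues. By the inclination lemma, $W^s(o)$ and $W^u(o)$ contain arbitrarily many disjoint arcs which are $C^1$-close to the local stable and the local unstable manifold, respectively. These arcs form a grid. Hence we can choose $Q$ so that the vertical segments $x\in\frac18\mathbb Z$ lie in $W^s(o)$ and the horizontal segments $y=0,\pm5$ lie in $W^u(o)$.

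Take a neighborhood of $o$ in which $f$ is topologically linear. Some iterate of $f$ maps all the vertical segments into the local stable manifold. It maps sufficiently thin strips around their parts $|y|\le9$ into the neighborhood, with the two long sides on opposite sides of the local stable manifold. Every stroke crosses one of these finitely many strips. Given any thin rectangle around the local unstable manifold, there is thus an iterate under which the image of every stroke runs through this rectangle lengthwise. A fixed further iterate of the local unstable manifold contains the three horizontal segments. The lemma follows if the rectangle is thin enough.
\end{proof}

Let $d$ be the pseudometric on $M$ obtained by measuring only the part of a path which lies in $S$. The map $F$ is $K$-Lipschitz for $d$, for some $K$. Fix $\varepsilon>0$ with the following property:
\begin{equation}\label{g:eps}
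\begin{gathered}
\text{if } z\in[-9,9]^2 \text{ and } d(z,z')\le(K+4)\varepsilon,\text{ then } z'\in Q\\
\text{and the coordinates of $z$ and $z'$ differ by less than }\tfrac1{10}.
\end{gathered}
\end{equation}
A triangulation of $M$ is called {\em fine} if its triangles have $d$-diameter less than $\varepsilon$. Choose one for which every cap lies inside a triangle. It remains fine when its vertices are moved slightly and when it is subdivided. Hence there are disjoint discs $B_1,\dots,B_\nu$ in the interior of $S$ such that every finite set meeting all of them is the vertex set of a fine triangulation.

\begin{defn}\label{d:dense}
A finite set $X$ in the interior of $S$ is {\em dense at stage $j$} if $F^j(X)$ meets each of $B_1,\dots,B_\nu$. A path is a stroke, bar or girdle {\em at stage $j$} if its image under $F^j$ is one.
\end{defn}

Put $\Sigma=M\setminus X$ and $d_j(z,z')=d(F^jz,F^jz')$. We apply $d_j$ and Definition~\ref{d:dense} in the universal cover $\tilde\Sigma$ by projecting to $\Sigma$. If $X$ is dense at stage $j$, let $\F_j$ be the preimage under $F^j$ of a fine triangulation with vertex set $F^j(X)$. Making its triangles ideal and gluing them without shear gives a complete hyperbolic metric of finite area on $\Sigma$. Geodesics at stage $j$ refer to this metric. The cusps of $\tilde\Sigma$ are defined topologically, so they do not depend on $j$. We write $[v,w]_j$ for the geodesic at stage $j$ between two cusps.

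If $Y\subset\tilde\Sigma$ is connected, the closed triangles of $\tilde\F_j$ meeting $Y$ form a subtree of the dual tree. Therefore
\begin{equation}\label{g:convex}
\text{their union is closed, convex, and within $d_j$-distance $\varepsilon$ of $Y$.}
\end{equation}
This gives a version of the bounded cancellation principle for free groups.

\begin{lem}\label{l:persist}
Let $X$ be dense at the stages $j,\dots,j+m$, where $m\ge1$. If $[v,w]_j$ contains a stroke at stage $j$, then $[v,w]_{j+m}$ contains $3^m$ disjoint bars at stage $j+m$, with $3^{m-1}$ of each height.
\end{lem}
\begin{proof}
Let $\eta_1,\dots,\eta_r$ be the edges of $\tilde\F_{j+1}$ crossed by $\gamma'=[v,w]_{j+1}$. They separate $v$ from $w$, so $\gamma=[v,w]_j$ meets them too, and its first visits to them occur in the same order. Cut both geodesics into $r+1$ pieces at these first visits. Each piece of $\gamma'$ lies in a connected set $Y$ of $d_{j+1}$-diameter at most $3\varepsilon$ which contains both ends of the corresponding piece of $\gamma$. For an inner piece $Y$ is a triangle. For an outer piece it is the union of the triangles at $v$ or at $w$, or at both if $r=0$.

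By~\eqref{g:convex} at stage $j$, the piece of $\gamma$ lies within $d_j$-distance $\varepsilon$ of $Y$, hence within $d_{j+1}$-distance $K\varepsilon$. So there is a homeomorphism $\gamma\to\gamma'$ moving points by at most $(K+3)\varepsilon$ for $d_{j+1}$. By Lemma~\ref{l:horse} and~\eqref{g:eps}, it maps each stroke at stage $j$ to an arc containing a bar of each height at stage $j+1$. Bars are strokes, and the lemma follows by induction.
\end{proof}

An ideal triangulation $\T$ of $\Sigma$ is a maximal system of disjoint, essential, pairwise non-homotopic simple arcs between punctures. It has $3(|X|-\chi(M))$ edges, and at every dense stage it can be realized by geodesics. We say that $\T$ {\em has a stroke at stage $j$} if one of its geodesic edges at that stage contains one. The geometric intersection number is denoted by $i$, and for triangulations it is summed over the edges. It is realized by geodesics.

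If an oriented geodesic crosses an edge $\eta$ of $\tilde\F_j$, every cusp other than the endpoints of $\eta$ lies either {\em behind} or {\em ahead of} $\eta$. We say that a cusp is behind a geodesic segment $\beta$ if it is behind the first edge met by $\beta$, and ahead of $\beta$ if it is ahead of the last one. A geodesic from a cusp behind $\beta$ to a cusp ahead of $\beta$ runs through the same triangles as $\beta$ between these two edges. By~\eqref{g:eps} we obtain the following.
\begin{itemize}
\item[($*$)] If $\beta$ lies in $[-7,7]^2$ and the $x$-coordinates of its endpoints differ by at least $1$, then every such geodesic contains a stroke.
\end{itemize}

\begin{lem}\label{l:polygon}
Let $v,w$ be vertices of an ideal polygon with $D$ vertices whose sides are edges of $\tilde\T$. Suppose that $3^m>2D$, that $X$ is dense at the stages $j,\dots,j+m$, and that $[v,w]_j$ contains a stroke at stage $j$. Then $\T$ has a stroke at stage $j+m$.
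\end{lem}
\begin{proof}
Consider the $3^m$ bars on $[v,w]_{j+m}$ given by Lemma~\ref{l:persist}. Call a cusp $z$ undecided for a bar if it is neither behind nor ahead of it. If $z$ were undecided for three bars, it would be an endpoint of every edge met by the middle one. That bar would have $d_{j+m}$-diameter at most $2\varepsilon$, contrary to~\eqref{g:eps}. Since $3^m>2D$, there is a bar for which no vertex of the polygon is undecided. The vertex $v$ is behind it and $w$ is ahead of it. So some side of the polygon leads from a cusp behind it to a cusp ahead of it, and ($*$) applies.
\end{proof}

For ideal triangulations $\T,\T'$ of $\Sigma$ we put
\begin{align*}
\Delta(\T,\T')&=\log\big(|X|+i(\T,\T')\big),\\
\lambda_j(\T)&=\min_c\,\log\big(1+i(c,\T)\big),
\end{align*}
where $c$ runs over the girdles at stage $j$ which avoid $X$.

\begin{defn}\label{d:pos}
Let $X$ be dense at all stages in $[a,b]$. The {\em position} $\pos(\T)$ is the first stage in $[a,b]$ at which $\T$ has a stroke. If there is none, $\pos(\T)=b+1$.
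\end{defn}

Part (iii) of the next proposition is the bottleneck mentioned in the introduction. It is an analogue of Minsky's contraction property~\cite{min}. Its proof builds a curve out of subarcs, as in the surgery arguments of~\cite{hpw}.

\begin{prop}\label{p:pos}
There is a constant $C_0$, depending only on $M$, such that for all $\T,\T'$ and all $j\in[a,b]$
\begin{itemize}
\item[(i)] $|\pos(\T)-\pos(\T')|\le\Delta(\T,\T')+C_0$,
\item[(ii)] $|\pos(\T)-j|\le\lambda_j(\T)+C_0$,
\item[(iii)] if $\pos(\T)<j<\pos(\T')$, then $\lambda_j(\T')\le\Delta(\T,\T')+C_0$.
\end{itemize}
\end{prop}
\begin{proof}
Positions never exceed $b+1$. When we bound them from above by Lemma~\ref{l:polygon}, we may therefore assume that all stages involved lie in $[a,b]$.

(i) The triangles of $\tilde\T'$ crossed by a lifted edge of $\T$ form a polygon with at most $i(\T,\T')+3$ vertices, among them the endpoints of the edge. Apply Lemma~\ref{l:polygon} at stage $\pos(\T)$, and then exchange $\T$ and $\T'$.

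(ii) Let $c$ be a girdle at stage $j$ and $D=i(c,\T)$. Let $\tilde c$ be a complete lift of $c$, let $\phi$ be the corresponding deck transformation, and let $U$ be the union of the triangles of $\tilde\F_j$ meeting $\tilde c$. By~\eqref{g:eps} and~\eqref{g:convex}, $U$ is closed, convex and $\phi$-invariant, and projects into the $\frac1{10}$-neighborhood of $A$. The polar angle lifts to a real function on $U$ which increases by $2\pi$ under $\phi$. Hence $\phi$ is not trivial. It is not parabolic either, since $U$ would then contain a horoball, and a small loop around a puncture near $A$ does not wind around the origin. So $\phi$ is hyperbolic and $U$ contains its axis. Thus the closed geodesic $c^*$ homotopic to $c$ winds once around the origin and stays in the $\frac1{10}$-neighborhood of $A$.

Within one period of the axis choose a segment $\beta$ from $x<-3$ to $x>3$, with endpoints on no edge of $\tilde\F_j$ or $\tilde\T$. It lies in a polygon made of at most $D+1$ triangles of $\tilde\T$. This polygon is the convex hull of its vertices, so it has a vertex behind $\beta$ and a vertex ahead of $\beta$. By ($*$) and Lemma~\ref{l:polygon} we get $\pos(\T)\le j+\log(1+D)+C_0$.

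Now suppose that $\pos(\T)=j-m$ with $m\ge1$. By Lemma~\ref{l:persist}, an edge of $\T$ contains $3^{m-1}$ disjoint bars of height $0$ at stage $j$. Each of them meets $c^*$, so $D\ge3^{m-1}$.

(iii) Realize $\T$ and $\T'$ by geodesics at stage $j$. By Lemma~\ref{l:persist}, an edge of $\T$ contains bars of heights $5$ and $-5$. Shorten them to arcs which lie in $A$ and join $x=-6$ to $x=6$. Together they meet $\T'$ at most $i(\T,\T')$ times.

Choose very small disjoint horodiscs around the punctures. Let $P$ be the part of the edges of $\T'$ outside the open horodiscs. It is a finite union of disjoint compact arcs. Let $R=[\frac92,\frac{11}2]\times[-\frac{23}4,\frac{23}4]$. As $\T'$ has no stroke at stage $j$, no component of the compact set $P\cap R$ meets both vertical sides of $R$. Hence there is a path in $R\setminus P$ from the bottom of $R$ to its top. For each horodisc in turn, replace the part of this path between its first and last visit by an arc of the boundary circle. If the path begins or ends in the horodisc, just delete that part. The result lies in $[4,6]\times[-6,6]$, leads from $y<-\frac{11}2$ to $y>\frac{11}2$, avoids $X$, and meets each edge of $\T'$ at most twice. There is a similar path in $[-6,-4]\times[-6,6]$.

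Each of these two paths meets each of the two shortened bars. Subpaths of the four form a girdle, which meets $\T'$ at most $i(\T,\T')+12(|X|-\chi(M))$ times.
\end{proof}

\section{Random configurations}

We now take random points as punctures. The next example shows why the periodic points of the horseshoe would not do.

\begin{example}
A disc of radius $r$ can be carried along any given path by a divergence--free field of bounded size, supported in a moving disc of radius $2r$. The $L^p$-length of this motion is $O(r^{2/p})$. For $p<\infty$, every braid is therefore realized by periodic orbits of maps of arbitrarily small norm. In particular $\tau_p(f)$ has no positive lower bound in terms of the entropy alone.
\end{example}

Let $x_1,x_2,\dots$ be independent points with law $\mu$, and $X_k=\{x_1,\dots,x_k\}$. Fix $n\ge1$ and an arbitrary smooth area-preserving isotopy $g_t$ from $\id$ to $F^n$. We denote its $L^1$-length by $\ell$.

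\begin{lem}\label{l:tri}
There are a random integer $N$ with $\E N\le1+C\ell$ and, almost surely, ideal triangulations $\T^k_0,\dots,\T^k_N$ of $M\setminus X_k$ for each $k\ge3$, such that
\begin{align}
&\Delta(\T^k_{s-1},\T^k_s)\le k^7, \label{g:T1}\\
&\lambda_j(\T^{k-1}_s)\le\lambda_j(\T^k_s)+k, \label{g:T2}\\
&\lambda_0(\T^k_0)\le k,\qquad\lambda_n(\T^k_N)\le k \label{g:T3}
\end{align}
for all $j,s$ and all $k\ge k_1$. The constant $k_1$ does not depend on $n$, on the isotopy or on the points.
\end{lem}
\begin{proof}
Fix $r_0$ smaller than the convexity radius of $M$. By a segment we mean here a geodesic of $M$ of length less than $r_0$. Two broken geodesics with $m$ and $m'$ segments have intersection number at most $mm'$, by general position.

For every set $Z$ of $k\ge3$ points, $M\setminus Z$ has an ideal triangulation $\T(Z)$ whose edges are homotopic to broken geodesics with at most $Ck^2$ segments in total. To see this, start with a fixed triangulation of $M$ by small convex triangles and insert the points of $Z$ one by one, subdividing along segments. This gives at most $Ck$ edges. Choose a spanning forest with exactly one point of $Z$ in each tree, and contract the trees to these points. The other edges become disjoint arcs, each homotopic to an edge path with at most $Ck$ segments. They cut $M$ into polygons with at most three sides. Discarding trivial and repeated arcs leaves $\T(Z)$.

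Let $r_k(t)$ be the minimum of $r_0$ and the mutual distances in $g_t(X_k)$, and put
\begin{equation*}
v_k(t)=\frac{\max_{l\le k}|u_t(g_tx_l)|}{r_k(t)},\qquad w(t)=\sum_{k\ge3}k^{-5}v_k(t).
\end{equation*}
At each time the points $g_tx_l$ are independent with law $\mu$. Hence
\begin{equation*}
\E v_k(t)\le\sum_{l\le k}\ \sum_{m<m'\le k}\E\Big[|u_t(x_l)|\Big(\frac1{r_0}+\frac1{\dist(x_m,x_{m'})}\Big)\Big]\le Ck^3\|u_t\|_{L^1}.
\end{equation*}
Here we integrate first over one of $x_m,x_{m'}$ which is different from $x_l$, and use~\eqref{g:kernel}. It follows that $\E\int_0^1w\le C\ell$. Put $N=1+\lfloor\int_0^1w\rfloor$, choose $0=t_0<\dots<t_N=1$ so that $w$ has integral at most one on each $[t_{s-1},t_s]$, and let $\T^k_s=g_{t_s}^{-1}\T(g_{t_s}X_k)$.

Each $[t_{s-1},t_s]$ is a union of $10k^5$ intervals on which $v_k$ has integral at most $\frac1{10}$. Since $|\dot r_k|\le2v_kr_k$, during such an interval each point moves less than a third of the initial value of $r_k$. So the points stay in disjoint convex discs, and their motion is homotopic to pushing them one after another along segments. A push replaces each segment of a broken geodesic which crosses its track by five segments, and it prolongs the ends at the moving point. This multiplies the number of segments by at most $7$. Therefore $i(\T^k_{s-1},\T^k_s)\le Ck^4\,7^{10k^6}$, which gives~\eqref{g:T1} for large $k$.

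For a closed curve $c$ and an essential arc $e$ in $M\setminus X_k$ we have
\begin{equation*}
i(c,e)\le i(c,\T^k_s)\big(1+i(e,\T^k_s)\big),
\end{equation*}
because two geodesic arcs in an ideal triangle cross at most once. (A peripheral $c$ is represented by a small horocycle.) Apply this to the edges of $\T^{k-1}_s$, using their broken geodesic representatives moved slightly off the last point. For them $i(e,\T^k_s)\le Ck^4$. Filling in $x_k$ does not increase $i(c,e)$. Hence $i(c,\T^{k-1}_s)\le Ck^5\,i(c,\T^k_s)$, which gives~\eqref{g:T2}.

Finally, fix a broken geodesic girdle in the interior of $A$. After a small perturbation it avoids $Z$ and has intersection number at most $Ck^2$ with $\T(Z)$. As $g_0=\id$ and $g_1=F^n$, this gives~\eqref{g:T3}.
\end{proof}

Since $F$ preserves $\mu$, the probability that $X_k$ is not dense at stage $j$ is at most $\nu e^{-ck}$, where $c=\min\mu(B_l)>0$. Fix $k_0\ge\max(k_1,C_0,20)$ with
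\begin{equation}\label{g:k0}
\sum_{k>k_0}k^9\,\nu e^{-c(k-1)}\le\frac16.
\end{equation}
Let $\kappa_j$ be the least $k\ge k_0$ such that $X_k$ is dense at stage $j$. It is almost surely finite. Put $\omega_j=\kappa_j^9$ if $\kappa_j>k_0$, and $\omega_j=0$ otherwise. Then $\E\omega_j\le\frac16$. The point of the next proposition is that the coefficient $B=2k_0^7$ does not grow with $k$.

\begin{prop}\label{p:ind}
Let $k\ge k_0$, $a\le b$ and $0\le s\le s'\le N$. If $\kappa_j\le k$ for all $j\in[a,b]$, then
\begin{equation*}
b-a\le B(s'-s)+\lambda_a(\T^k_s)+\lambda_b(\T^k_{s'})+k^9+\sum_{j=a}^b\omega_j.
\end{equation*}
\end{prop}
\begin{proof}
Write $P(r)=\pos(\T^k_r)$, with respect to $X_k$ and $[a,b]$. By Proposition~\ref{p:pos}(ii) it suffices to prove
\begin{equation}\label{g:goal}
P(s')-P(s)+2C_0\le B(s'-s)+k^9+\sum_{j=a}^b\omega_j.
\end{equation}
For $k=k_0$ this follows from Proposition~\ref{p:pos}(i) and~\eqref{g:T1}. Let $k>k_0$ and assume the proposition for $k-1$. We may suppose that $P(s)<P(s')$.

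For $P(s)\le j<P(s')$ let $s_j$ be the least $r\ge s$ with $P(r)>j$. These numbers lie in $(s,s']$ and do not decrease with $j$. Call an integer $j$ with $P(s)<j<P(s')$ {\em fast} if $s_j=s_{j-1}$. In that case $P(s_j-1)<j<P(s_j)$, so Proposition~\ref{p:pos}(iii), \eqref{g:T1} and~\eqref{g:T2} give
\begin{equation}\label{g:fast}
\lambda_j(\T^{k-1}_{s_j})\le k^7+C_0+k\le3k^7.
\end{equation}
If $j$ is not fast, then $s_j-s_{j-1}\ge1$.

Let $q$ be the number of integers $j$ strictly between $P(s)$ and $P(s')$ with $\kappa_j=k$. The other integers in this range form at most $q+1$ intervals, on which $\kappa_j\le k-1$. Let $I=[j_1,j_2]$ be one of them. We claim that its cardinality satisfies
\begin{equation}\label{g:I}
|I|\le B(s_{j_2}-s_{j_1-1})+H+\sum_{j\in I}\omega_j,\qquad H=1+6k^7+(k-1)^9.
\end{equation}
If no element of $I$ is fast, then $|I|\le s_{j_2}-s_{j_1-1}$. Otherwise let $a'$ and $b'$ be its first and last fast element. Then $a'-j_1\le s_{a'}-s_{j_1-1}$ and $j_2-b'\le s_{j_2}-s_{b'}$. The induction hypothesis and~\eqref{g:fast} give
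\begin{equation*}
b'-a'\le B(s_{b'}-s_{a'})+6k^7+(k-1)^9+\sum_{j\in I}\omega_j.
\end{equation*}
Adding these three inequalities proves~\eqref{g:I}.

The intervals $[s_{j_1-1},s_{j_2}]$ have disjoint interiors. Summing over $I$ we find
\begin{equation*}
P(s')-P(s)\le B(s'-s)+(q+1)(H+1)+\sum_{a\le j\le b,\ \kappa_j<k}\omega_j.
\end{equation*}
Now $H+1+2C_0\le k^9$, and each of the $q$ omitted stages has $\omega_j=k^9$. This proves~\eqref{g:goal}.
\end{proof}

\begin{thm}\label{t:entropy}
If $f\in G$ has positive topological entropy, then $\tau_1(f)>0$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{p:ind} with $[a,b]=[0,n]$, $[s,s']=[0,N]$ and $k=\max_{0\le j\le n}\kappa_j$. Either $k=k_0$ or $k^9$ is one of the $\omega_j$. Together with~\eqref{g:T3} this yields
\begin{equation*}
n\le BN+2k^9+\sum_{j=0}^n\omega_j\le BN+2k_0^9+3\sum_{j=0}^n\omega_j.
\end{equation*}
Taking expectations we obtain $n\le B(1+C\ell)+2k_0^9+\frac12(n+1)$. The isotopy was arbitrary, so $\tau_1(F)\ge1/(2BC)$. Since $F$ is a power of $f$, the theorem follows.
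\end{proof}

\section{Maps of zero entropy and the undistortion theorem}

In the two lemmas of this section $f\in G$ has zero topological entropy. The structure theory of such maps began with Franks and Handel~\cite{fh2}, who treated genus zero. For Hamiltonian maps in higher genus, the existence of an invariant annulus with a nontrivial rotation interval is attributed in~\cite{as} to forthcoming work of Guih\'eneuf, Le Calvez, Passeggi and Tal. We do not use that work, and derive what we need from~\cite{lt}.

Let $h$ be a homeomorphism. For points or ends $z,z'$ we write $z\to z'$ if every neighborhood of $z$ has a positive iterate meeting any given neighborhood of $z'$. A {\em Birkhoff cycle} is a finite sequence $z_1\to\dots\to z_m\to z_1$. On an open annulus, a point is {\em non-escaping} if its forward orbit does not tend to an end. Its rotation number, for a given lift, is the limit of its average angular displacement along the times at which it lies in a compact set.

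\begin{thm}[Le Calvez--Tal]\label{t:lt}
Let $h$ be a homeomorphism, isotopic to the identity, all of whose invariant probability measures have zero entropy. In {\rm(i)--(iii)} it acts on the open annulus, and in {\rm(iv)} on the sphere.
\begin{itemize}
\item[(i)] Every non-escaping point has a rotation number $\rho$. The function $\rho$ is continuous on the set of non-escaping nonwandering points, and constant on each Birkhoff cycle of non-escaping points.
\item[(ii)] If $\rho$ takes two values, the two ends do not form a Birkhoff cycle.
\item[(iii)] If $h$ has no fixed point, no recurrent point has $\rho\in\mathbb Z$.
\item[(iv)] Every recurrent point which is not fixed lies in an invariant open annulus without fixed points, on which $h$ is isotopic to the identity.
\end{itemize}
\end{thm}
This is contained in Theorem~A, Corollary~C, Propositions~D and~F, and Theorem~G of~\cite{lt}. There it is only assumed that $h$ has no topological horseshoe.

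Let $\bar S$ be the closed surface obtained from $M$ by collapsing each cap to a point. The induced homeomorphism $\bar f$ preserves the image of $\mu$, which has full support and no atoms. Fix an isotopy in $G$ from $\id$ to $f$, and take a Hamiltonian one if $S$ is the torus and $f$ is Hamiltonian. It determines lifts, both denoted by $\tilde f$, to the universal covers $\tilde M$ of $M$ and $\Pi$ of $\bar S$. In positive genus these lifts extend by the identity to the circle at infinity.

We shall apply Theorem~\ref{t:lt}(i) to closed annuli by attaching collars $S^1\times[0,1)$. On a collar attached to a circle at infinity we use the time-one map of $\dot\varphi=r$, $\dot r=-r^2(1-r)$. Its orbits spiral onto the whole circle, so that
\begin{equation}\label{g:circle}
\xi\to\xi'\quad\text{for any two points of the same circle at infinity.}
\end{equation}
On other collars we use the product of the boundary map with the identity. All maps obtained from $\bar f$ by lifting, restricting, and attaching points, circles and such collars satisfy the entropy hypothesis. Indeed, an ergodic measure is either carried by the attached parts, or it projects to an invariant measure of $f$ by a countable-to-one map, and such maps preserve entropy.

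We also note a consequence of Poincar\'e recurrence. If the forward or the backward orbit of an open set lies in a compact set of finite area, then so does its full orbit, and its points are nonwandering.

\begin{lem}\label{l:twist}
We have $\tau_1(f)>0$ in each of the following cases.
\begin{itemize}
\item[(A)] $\bar S$ is a sphere, $f\ne\id$, and $\bar f$ has at least three fixed points.
\item[(B)] $\bar S$ has positive genus, and $\tilde f$ has a periodic point in $\Pi$ which is not fixed.
\end{itemize}
\end{lem}
\begin{proof}
We first construct an annulus with a continuous nonconstant rotation number. Consider the sphere $\bar S$ in case (A) and the sphere $\Pi\cup\{\infty\}$ in case (B). Let $z_0$ be a recurrent point which is not fixed. Let $b$ be a fixed point, with $b=\infty$ in case (B). The annulus around $z_0$ given by Theorem~\ref{t:lt}(iv) has two complementary components, both invariant. By the Cartwright--Littlewood theorem, the one not containing $b$ contains a fixed point $a$. By Theorem~\ref{t:lt}(iii), the rotation number of $z_0$ in the complement of $\{a,b\}$ is not an integer.

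Compactify this complement to a closed annulus $\A$. At an ordinary point we add the circle of directions, at a collapsed point the boundary circle of $S$, and at $\infty$ the circle at infinity. In case (B) we normalize $\rho$ to vanish on the last circle.

In case (A) every point of $\A$ is nonwandering. So $\rho^*=\rho$ is continuous on $\A$. It is not constant, since it is an integer at a third fixed point.

In case (B) put $\rho^*=\rho$ at nonwandering points and $\rho^*=0$ elsewhere. Let $\rho(z)\ne0$. By~\eqref{g:circle} and Theorem~\ref{t:lt}(i), we cannot have $\xi'\to z\to\xi$ with $\xi,\xi'$ at infinity. Hence $z$ has a neighborhood whose forward or backward orbit stays away from the circle at infinity. This neighborhood consists of nonwandering points. As the nonwandering set is closed, $\rho^*$ is continuous on $\A$. It vanishes at infinity but not at $z_0$.

In both cases $\rho^*$ is invariant and takes only finitely many values on $\partial\A$. Choose an irrational value $\alpha$ of $\rho^*$ and a bounded open interval $J\ni\alpha$ whose closure contains neither $0$ nor a boundary value. Let $V$ be a component of $\{\rho^*\in J\}$ in which $\alpha$ is attained. The set $\{\rho^*\in J\}$ is relatively compact in the interior of $\A$ and so has finite area. Hence $V$ is invariant under some power $\tilde f^r$. On $V$ the function $\rho=\rho^*$ is not constant, because its values on $\partial V$ are endpoints of $J$. Moreover, $V$ contains a Jordan curve separating $a$ from $b$. Otherwise the angle would lift to a real function on $V$, and $r\rho$ would be an integer at all recurrent points of $V$, hence everywhere on $V$.

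We now compute an asymptotic linking number. Replace $f$ by $f^r$ and $V$ by its preimage in $\tilde M$. If $a$ or $b$ is a collapsed cap, replace it by the center of that cap. Identify $\tilde M$ conformally with the Riemann sphere, the plane or the unit disc. Let $D_a$ and $D_b$ be the components of $\tilde M\setminus\overline V$ containing $a$ and $b$. They are invariant, simply connected, relatively compact and of positive measure. In case (B) we take instead $D_b=\{\infty\}$, with mass one. Following~\cite{gg, bs}, consider
\begin{equation*}
\theta(x,y,z,w)=\frac1{2\pi}\arg\frac{(z-x)(w-y)}{(z-y)(w-x)}\in\mathbb R/\mathbb Z
\end{equation*}
on the connected set where $\{x,y\}\cap\{z,w\}=\emptyset$. In case (B) we keep $y=\infty$ throughout. Let $\Theta_g$ be the total change of $\theta$ along the lift of an isotopy from $\id$ to $g\in G$. It is the unique continuous real lift of $\theta\circ\tilde g-\theta$ which vanishes for $z=w$. Different isotopies give lifts $\tilde g$ which differ at most by a translation of the plane. So $\Theta_g$ depends only on $g$.

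Each of the moving points, say $z$, contributes at most
\begin{equation*}
C|\dot z|\Big(1+\frac1{\dist(z,x)}+\frac1{\dist(z,y)}\Big)
\end{equation*}
to $|\dot\theta|$, the last term being absent in case (B). On the sphere one sees this by rotating $z$ to $0$. In the unit disc it follows from $1-|z|\le C|z-x|(1+1/\dist(z,x))$. Integrate over the invariant set $Y=D_a\times D_b\times V\times V$, which has finite measure. By~\eqref{g:kernel} and the invariance of the measure under the isotopy,
\begin{equation*}
\|\Theta_g\|_{L^1(Y)}\le C\|g\|_1.
\end{equation*}
The functions $\Theta_{f^n}$ are the Birkhoff sums of $\Theta_f$. By the mean ergodic theorem, $\Theta_{f^n}/n$ converges in $L^1(Y)$ to a function $\Lambda$, and $\|\Lambda\|_{L^1(Y)}\le C\tau_1(f)$.

Since $D_a\times D_b$ is contractible, $\theta(x,y,z,w)-\theta(a,b,z,w)$ lifts to a continuous real function $\psi$ on $Y$. Comparing both sides at $z=w$ we get
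\begin{equation*}
\Theta_{f^n}(x,y,z,w)=\Theta_{f^n}(a,b,z,w)+(\psi\circ\tilde f^n-\psi)(x,y,z,w).
\end{equation*}
After division by $n$ the last term tends to zero in measure. The first term tends to $\pm(\rho(z)-\rho(w))$, where $\rho$ now refers to the new $f$. Thus $\Lambda\ne0$ on a set of positive measure, and $\tau_1(f)>0$.
\end{proof}

\begin{lem}\label{l:drift}
Suppose that $\bar S$ has positive genus and that the mean rotation vector of $\bar f$ in $H_1(\bar S,\mathbb R)$ vanishes. Suppose that $\tilde f$ has a fixed point, and that $\tilde f^r(\tilde z)=T\tilde z$ for some $\tilde z\in\Pi$, $r\ge1$ and some deck transformation $T\ne\id$. Then $\dist(\tilde f^nx,x)$ grows linearly for all $x$ in a set of positive measure.
\end{lem}
\begin{proof}
Let $h$ be the map induced by $\tilde f$ on the open annulus $\Pi/\langle T\rangle$. The image $z$ of $\tilde z$ has rotation number $1/r$. It suffices to find a neighborhood of $z$ with relatively compact orbit. Then Theorem~\ref{t:lt}(i) shows that all points near $z$ have nonzero rotation number.

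Let $E,E'$ be the two ends, and suppose for the moment that $E\not\to E'$. The forward orbit $W$ of a small open neighborhood of $E$ then misses a neighborhood of $E'$, and $h(W)\subset W$. The area of $W\setminus h(W)$ is the flux of $h$. Up to sign this is the intersection number of the class of $T$ with the mean rotation vector, so it is zero. Therefore
\begin{equation}\label{g:W}
h(\overline W)=\overline W.
\end{equation}

If $\bar S$ is a torus, $h$ has the rotation numbers $0$ and $1/r$. By Theorem~\ref{t:lt}(ii) we can label the ends so that $E\not\to E'$. The translates of $\overline W$ under the deck group are invariant as well. The difference of two suitable translates is a relatively compact invariant neighborhood of $z$.

If $\bar S$ has genus at least two, compactify the annulus by its two circles at infinity. They consist of fixed points with rotation number zero. Suppose that $z$ has no neighborhood of the required kind. Then $E_1\to z\to E$ for some ends $E_1,E$. We claim that $z$ lies on a Birkhoff cycle whose other members are ends. This is clear if $E_1=E$ or $E\to E_1$. Otherwise~\eqref{g:W} holds for every small neighborhood of $E$. Then $z\to E$ gives $z\in\overline W$ for all of them, that is, $E\to z$. This proves the claim. By compactness and~\eqref{g:circle}, we obtain a Birkhoff cycle containing $z$ and a point at infinity. This contradicts Theorem~\ref{t:lt}(i).
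\end{proof}

The last ingredient is a theorem of Le Calvez~\cite{lc1, lc2}, cf.\ also~\cite[Theorem~A and the remarks following it]{glp}. Let a homeomorphism of a closed oriented surface of positive genus be isotopic to the identity and preserve a probability measure of full support with mean rotation vector zero. Then it has a contractible fixed point and, unless it is the identity, periodic points of arbitrarily large period.

\begin{thm}\label{t:main}
Let $f\in G$ satisfy one of the following conditions.
\begin{itemize}
\item[(i)] $\chi(S)<0$ and $f\ne\id$.
\item[(ii)] $S$ is the torus and $f\ne\id$ is Hamiltonian.
\item[(iii)] $S$ is the sphere, the disc or the annulus, and $f$ has infinite order and more than $\chi(S)$ periodic points in the interior of $S$.
\end{itemize}
Then there is $c>0$ such that
\begin{equation*}
\|f^n\|_p\ge c\,|n|\qquad\text{for all }n\in\mathbb Z\text{ and }1\le p\le\infty.
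\end{equation*}
\end{thm}
\begin{proof}
By subadditivity $\|f^n\|_p\ge\|f^n\|_1\ge|n|\tau_1(f)$, so we have to show that $\tau_1(f)>0$. By Theorem~\ref{t:entropy} we may assume that $f$ has zero entropy.

If $S$ has genus zero, its $2-\chi(S)$ boundary circles become fixed points of $\bar f$. Hence Lemma~\ref{l:twist}(A) applies to $f$ in case (i), and to a power of $f$ in case (iii).

Let $S$ have positive genus and suppose that $\tau_1(f)=0$. We have
\begin{equation}\label{g:disp}
\int_S\dist(\tilde f^n\tilde x,\tilde x)\,d\mu(x)\le C\|f^n\|_1.
\end{equation}
In case (i) this holds because every isotopy from $\id$ to $f^n$ lifts to one ending at $\tilde f^n$. In case (ii) the lift may end at $\tilde f^n+m$ for a lattice vector $m$. But $m$ is then the mean displacement of the isotopy, so $|m|$ is bounded by its $L^1$-length, and~\eqref{g:disp} holds again.

By~\eqref{g:disp} the mean rotation vector vanishes, and no set of positive measure has linearly growing displacement. The theorem of Le Calvez gives a fixed point of $\tilde f$ and a periodic point of $\bar f$ which is not fixed. By Lemma~\ref{l:drift} the lifts of the latter are periodic. Now Lemma~\ref{l:twist}(B) gives $\tau_1(f)>0$, a contradiction.
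\end{proof}

A nontrivial map of the disc or annulus which is the identity near the boundary has infinite order, so it satisfies (iii). The theorem remains true if the norm is defined by Hamiltonian or compactly supported isotopies only, since this can only increase it. The bound in (iii) is sharp: an irrational rotation has exactly $\chi(S)$ interior periodic points, and its iterates are bounded.

\begin{thebibliography}{99}
\bibitem{as} H.~Alizadeh, E.~Shelukhin, {\em Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms}, arXiv:2610.12279.
\bibitem{ak} V.~I.~Arnold, B.~A.~Khesin, {\em Topological Methods in Hydrodynamics}, Springer, 1998.
\bibitem{bg} M.~Benaim, J.-M.~Gambaudo, {\em Metric properties of the group of area preserving diffeomorphisms}, Trans. Amer. Math. Soc. 353 (2001), 4661--4672.
\bibitem{br} M.~Brandenbursky, {\em Bounded classes, entropy and $L^p$-geometry of area-preserving diffeomorphism groups}, arXiv:2612.00317.
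\bibitem{bms} M.~Brandenbursky, M.~Marcinkowski, E.~Shelukhin, {\em The Schwarz--Milnor lemma for braids and area-preserving diffeomorphisms}, arXiv:2105.04658.
\bibitem{bs} M.~Brandenbursky, E.~Shelukhin, {\em The $L^p$-diameter of the group of area-preserving diffeomorphisms of $S^2$}, Geom. Topol. 21 (2017), 3785--3810.
\bibitem{er} Y.~Eliashberg, T.~Ratiu, {\em The diameter of the symplectomorphism group is infinite}, Invent. Math. 103 (1991), 327--340.
\bibitem{fh1} J.~Franks, M.~Handel, {\em Distortion elements in group actions on surfaces}, Duke Math. J. 131 (2006), 441--468.
\bibitem{fh2} J.~Franks, M.~Handel, {\em Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. 16 (2012), 2187--2284.
\bibitem{gg} J.-M.~Gambaudo, \'E.~Ghys, {\em Enlacements asymptotiques}, Topology 36 (1997), 1355--1379.
\bibitem{gl} J.-M.~Gambaudo, M.~Lagrange, {\em Topological lower bounds on the distance between area preserving diffeomorphisms}, Bol. Soc. Brasil. Mat. 31 (2000), 9--27.
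\bibitem{glp} P.-A.~Guih\'eneuf, P.~Le Calvez, A.~Passeggi, {\em Area preserving homeomorphisms of surfaces with rational rotational direction}, arXiv:2305.05755.
\bibitem{hpw} S.~Hensel, P.~Przytycki, R.~Webb, {\em 1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. 17 (2015), 755--762.
\bibitem{kat} A.~Katok, {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.
\bibitem{lc1} P.~Le Calvez, {\em Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. IH\'ES 102 (2005), 1--98.
\bibitem{lc2} P.~Le Calvez, {\em Periodic orbits of Hamiltonian homeomorphisms of surfaces}, Duke Math. J. 133 (2006), 125--184.
\bibitem{lt} P.~Le Calvez, F.~Tal, {\em Topological horseshoes for surface homeomorphisms}, Duke Math. J. 171 (2022), 2519--2626; arXiv:1803.04557.
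\bibitem{min} Y.~Minsky, {\em Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996), 121--136.
\bibitem{pol} L.~Polterovich, {\em Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002), 655--686.
\bibitem{vog} T.~Vogel, {\em On the asymptotic linking number}, Proc. Amer. Math. Soc. 131 (2003), 2289--2297.
\end{thebibliography}

\end{document}
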